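\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\ball}{\mathsf{B}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\Loc}{\textsf{Localize}}

\title{Four-Additive Spanners Below the $n^{7/5}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $+\beta$ spanner of an undirected unweighted graph on $n$ vertices is a subgraph in which no distance grows by more than $\beta$. The optimal size exponent is $3/2$ for $\beta=2$ and $4/3$ for every constant $\beta\ge 6$. For $\beta=4$, the best exponent has remained $7/5$ since [Chechik, 2013].

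As our primary result, we show that every graph has a $+4$ spanner with $O(n^{7/5-\delta})$ edges, where $\delta>0$ is a (very small) absolute constant. The spanner can be computed in deterministic polynomial time.

This follows from our second result, on exact subset distance preservers: all distances among any $n^{3/5+\delta}$ vertices can be preserved with $O(n^{7/5-\delta})$ edges. The previous bound for $n^{3/5}$ vertices was $O(n^{22/15})$ [Bodwin and Vassilevska Williams, 2016]. The proof rests on two new entropy inequalities for systems of unique paths in a partial order.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Let $G$ be an undirected unweighted graph on $n$ vertices. A subgraph $H\subseteq G$ is a \emph{$+\beta$ spanner} of $G$ if $\dist_H(u,v)\le \dist_G(u,v)+\beta$ for all vertices $u,v$. The basic question is how many edges such a subgraph needs in the worst case.

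For most constants $\beta$ the exponent is known. Every graph has a $+2$ spanner with $\tilde O(n^{3/2})$ edges \cite{ACIM99}, and dense graphs of girth six show that this exponent is optimal. Every graph has a $+6$ spanner with $O(n^{4/3})$ edges \cite{BKMP10}, and Abboud and Bodwin \cite{AB17} proved that no constant error allows a smaller exponent. Below $n^{4/3}$ edges the error has to grow with the distance. In that regime, the sublinear additive spanners of Tan and Zhang \cite{TZ23} almost match the lower bounds of Abboud, Bodwin and Pettie \cite{ABP18}.

The case missing from this picture is $\beta=4$. Chechik \cite{Che13} constructed $+4$ spanners with $\tilde O(n^{7/5})$ edges, while the best published lower bound is $\Omega(n^{4/3})$ \cite{Woo06}. Her construction has since been made faster \cite{Ald21,LL24} and extended to weighted graphs \cite{ABS20}. Recently, better $+4$ spanners were found for sets of fewer than $n^{7/6}$ demand pairs \cite{CCTY26}. To our knowledge, the exponent $7/5$ for all pairs has not been improved.

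A related object is the \emph{distance preserver} of Coppersmith and Elkin \cite{CE06}, a subgraph that keeps the exact distance for each of $p$ given pairs. When the pairs are all pairs of a set $S$, it is called a \emph{subset preserver}. A standard clustering argument turns a subset preserver for $\tilde O(n/d)$ vertices into a $+4$ spanner at the price of $O(nd)$ more edges. Known preservers are too large for this route even to recover Chechik's bound. For $|S|=n^{3/5}$, the best bound is $O(n^{2/3}p^{2/3}+np^{1/3})=O(n^{22/15})$ \cite{BV21}; the recent improvement in \cite{CCTY26} applies to $p\le n$.

\subsection{Our results}

\paragraph{Additive spanners.} Our primary result is a polynomial improvement of Chechik's bound.

\begin{theorem}\label{thm:spanner}
There is a constant $\delta_0>0$ such that every undirected unweighted graph on $n$ vertices has a $+4$ spanner with $O(n^{7/5-\delta_0})$ edges. Such a spanner can be computed in deterministic polynomial time.
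\end{theorem}

\paragraph{Subset distance preservers.} A preserver is \emph{minimal} if it stops being a preserver when any one edge is deleted. Theorem~\ref{thm:spanner} follows from a bound that holds for all minimal subset preservers.

\begin{theorem}\label{thm:preserver}
There is a constant $\delta>0$ such that the following holds for all large $n$. For every undirected unweighted graph on $n$ vertices and every set $S$ of at most $n^{3/5+\delta}$ vertices, every minimal subset preserver for $S$ has at most $n^{7/5-\delta}$ edges.
\end{theorem}

\begin{remark}
The constants $\delta_0$ and $\delta$ are effective but extremely small. We show that $7/5$ is not the true exponent of $+4$ spanners; we do not determine the true exponent. The proof uses unit edge lengths and makes no claim about weighted graphs.
\end{remark}

\subsection{Technical overview}

This overview is informal and ignores small polynomial factors. Suppose that a minimal preserver for $|S|=n^{3/5}$ has average degree $d=n^{2/5}$. After pruning, we obtain a family of shortest paths, each with at least $\ell=n^{1/5}$ \emph{private} edges, which its demand pair needs and no other pair needs. Orient each path, and call its last vertex its \emph{sink}.

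\paragraph{An argument that stops at $7/5$.} Pick a vertex $z$ and keep the paths that lead almost straight away from $z$. Long pieces of these paths are chains in the BFS order from $z$. Each sink $T$ defines a down-set in this order, namely the vertices on almost shortest routes from $z$ to $T$. A path that meets a path to $T$ at a private edge must leave this down-set at once. A chain leaves a down-set only once, so the paths to $T$ can fill at most a $1/\ell$ fraction of it. On the other hand, double counting shows that they fill a $d/|S|$ fraction.

This just fails to give a contradiction, in two ways. First, $d/|S|$ equals $1/\ell$. Second, the kept paths have to meet each other. A path has $\ell d$ neighbors that can serve as $z$, so only $d\cdot \ell d/n=1$ of the $d$ paths through a vertex is sure to be kept.

\paragraph{Two new inequalities.} Lemma~\ref{lem:growth} removes the second obstacle. It implies that, for every constant $K$ and every sufficiently small power $\sigma$ of $n$, a ball of radius $\sigma$ around a run of private edges has at least $d\sigma^K$ vertices. If we allow $z$ to be at distance $\sigma$ from the path, we therefore lose a factor $\sigma^2$ in the counting, but keep about $\sigma^{K}$ paths through each vertex.

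Lemma~\ref{lem:cut} removes the first obstacle. If $q$ paths pass through each vertex, it improves the fraction $1/\ell$ to $1/(\ell q^{c_0})$, where $c_0>0$ does not depend on $q$. Taking $K$ much larger than $1/c_0$ gives the contradiction. There remains the case where the private edges of a path are far apart. Then the stretches between them are heavily shared, and the basic argument already succeeds on the vertices of these stretches.

Both lemmas are proved by conditioning on two \emph{hubs}, one before and one after a window of a random path. We choose hubs that carry as little information as possible. Resampling a vertex of the window given the two hubs produces another hub, so minimality limits how far the conditioned paths can spread. The gain comes from the fact that a hub lies near the boundary of a down-set, and such boundaries are thin.

\paragraph{Earlier ideas that we use.} Grouping shortest paths by a nearby vertex, and using the monotonicity of distance differences along them, is due to Bodwin and Vassilevska Williams \cite{BV21}. The bound $1/\ell$ is analogous to the count for sourcewise reachability preservers in \cite{AB24}; related path systems are studied in \cite{BHT23}. Private edges and demand removal appear in Chen, Chen, Tan and Yang \cite{CCTY26}, who also prove that balls grow at least quadratically when the paths are edge-disjoint. Lemma~\ref{lem:growth} raises this growth to every fixed power, for small radii. Conditional resampling \cite{ZY98} and the stabilization of entropy increments along a random walk \cite{KV83} are standard tools.

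\subsection{Organization}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:systems} introduces path systems. The two inequalities are proved in Sections~\ref{sec:growth} and~\ref{sec:cut}. We prove Theorem~\ref{thm:preserver} in Section~\ref{sec:preserver} and Theorem~\ref{thm:spanner} in Section~\ref{sec:spanner}.

\section{Preliminaries}\label{sec:prelim}

All graphs are undirected and unweighted, and $\ball(v,r)$ is the set of vertices within distance $r$ of $v$. \textbf{Logarithms and entropies are to the base $n$}, except for $\ln$. Asymptotic notation refers to $n\to\infty$ and may depend on all constants fixed so far. We write $x_+=\max\{x,0\}$.

All random variables have finite support. We write $\HH$ for entropy, $\II$ for mutual information, and $\pp(U\mid V)$ for the conditional probability of the observed value of $U$ given the observed value of $V$. A \emph{copy of $U$ given $V$} is a variable $U'$ such that $(U',V)$ has the law of $(U,V)$ and, given $V$, it is independent of everything defined before. We use data processing and the identities
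\begin{align}
\II(U;V\mid Z)&=\II(U;V)+\II(V;Z\mid U)-\II(V;Z),\label{eq:chain}\\
\II(U;Z_1,Z_2)&=\II(U;Z_1)+\II(U;Z_2)-\II(Z_1;Z_2)\quad\text{if $Z_1,Z_2$ are independent given $U$.}\label{eq:two}
\end{align}
The following standard facts also hold conditionally on a further variable.
\begin{enumerate}[label=(F\arabic*)]
\item If an event has probability $p$ under the law of $(U,V)$ and at most $q$ under the product of its marginals, then $\II(U;V)\ge p\log(1/q)-\log 2$. This is data processing for relative entropy.
\item If $Q\ge0$ has total mass $O(1)$, then $\EE\big(\log\frac{Q(U)}{\pp(U)}\big)_+=o(1)$. This is Jensen's inequality for $\log(1+x)$. In particular, $\EE\big(\log\frac{\pp(U\mid V)}{\pp(U)}\big)_+\le \II(U;V)+o(1)$.
\item If $U$ takes $n^{O(1)}$ values, then $\HH(U\mid V)$ changes by $o(1)$ when we discard an event of probability $o(1)$, or alter $U$ on such an event.
\end{enumerate}

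\section{Path Systems}\label{sec:systems}

This section sets up the objects to which our two inequalities apply. We write $x\to y$ for a (reflexive) partial order. A set $F$ is a \emph{down-set} if $x\to y$ and $y\in F$ imply $x\in F$.

\subsection{Definitions and the basic bound}

\begin{definition}
Let $n^{\Omega(1)}\le t\le n$. A \emph{path system} of length $t$ is a random tuple consisting of a \emph{context} $W$, vertices $X_1,\dots,X_t$, a \emph{name} $N$, an integer \emph{rank} $u$, and a \emph{cut} $A$. Each value of $W$ determines a partial order on a set of $n$ vertices. The pair $(W,A)$ determines a down-set, also denoted by $A$. We require the following.
\begin{enumerate}[label=(S\arabic*)]
\item In every outcome, $X_1\to\cdots\to X_t$, and all these vertices are in $A$.
\item If two outcomes with the same context have $N\ne N'$, $u\ge u'$, and $X_i=X'_j$ with $j<t$, then $X'_{j+1}\notin A$.
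\end{enumerate}
The system is \emph{unranked} if $u$ is constant.
\end{definition}

Indices are taken modulo $t$. Let $\iota$ be an independent uniform index, let $X=X_\iota$, and let the \emph{state} $\omega$ be the outcome together with $\iota$. \textbf{When working with a system, all laws, copies, independence statements and entropies are conditional on its context.} Numerical quantities are then averaged over the context. The parameters of a system are
\[
\lambda=\II(X_\iota;X_{\iota+1}),\qquad \mu=\II(A;X),\qquad \chi=\EE\,\pp(N\mid X),\qquad \Delta_D=\EE\big(D+\log \pp(N\mid X)\big)_+ .
\]
A small value of $\Delta_D$ says that about $n^D$ or more names pass through a typical vertex. By Markov's inequality,
\begin{equation}\label{eq:chi}
\chi\le 2\Delta_D/D+n^{-D/2}.
\end{equation}
The cyclic sequence $X_1,\dots,X_t$ leaves any down-set at most once. So for every down-set $F$ that depends only on the context, and every $h\ge0$,
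\begin{equation}\label{eq:exit}
\Pr[X_\iota\in F,\ X_{\iota+h}\notin F]\le h/t .
\end{equation}

A \emph{fresh successor} of a vertex $x$ is obtained by sampling a new state subject to $X=x$ and returning its vertex $X_{\iota+1}$. In an unranked system, (S2) shows that a fresh successor of $X$ lies in $A$ with probability at most $\chi+1/t$.

\begin{lemma}\label{lem:basic}
Every path system satisfies $\mu\ge \log t-3\sqrt\chi-o(1)$.
\end{lemma}
\begin{proof}
Let $\zeta=\max\{\sqrt\chi,1/\ln n\}$. Call $(A,x)$ \emph{critical} if $x\in A$ and a fresh successor of $x$ is outside $A$ with probability at least $\zeta/4$. By \eqref{eq:exit}, an independent pair is critical with probability at most $4/(\zeta t)$.

Now take the state $\omega$ and a copy $\omega'$ of it given $X$. Consider the three conditions
\[
\Pr[u'\le u\mid\omega]\ge\zeta,\qquad \Pr[N'=N\mid \omega]\le\zeta/2,\qquad \Pr[\iota'=t\mid\omega]\le\zeta/4.
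\]
The first fails with probability at most $\zeta$, since $u$ and $u'$ are independent and identically distributed given $X$. By Markov's inequality, the others fail with probability at most $2\zeta$ and $o(1)$. When all three hold, $(A,X)$ is critical by (S2). The lemma follows from (F1) and $\log t\le1$.
\end{proof}

\paragraph{Refinements.} Let $n^{\Omega(1)}\le s\le t\,n^{-\Omega(1)}$, and let $W'$ be a random variable generated from $\omega$. The \emph{window} of length $s$ is $(V_1,\dots,V_s)=(X_{\iota+1},\dots,X_{\iota+s})$. The \emph{refinement by $W'$} has context $(W,W')$, has the window as its vertices, and keeps $N,u,A$. We discard the outcomes in which the window wraps around, which have probability $o(1)$. The result is a path system of length $s$, and we mark its parameters with a prime.

Our calculations are made before discarding. Let $V$ be a uniformly random entry of the window, so that $(V,N,A)$ has the law of $(X,N,A)$.

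\begin{observation}\label{obs:refine}
Up to additive terms $o(1)$, the refinement lowers $\HH(X)$ by $\II(V;W')$, and
\[
\mu'=\II(A;V\mid W'),\qquad \lambda'\le\lambda-2\,\II(V;W')+\II(\omega;W'),\qquad \Delta'_D\le\Delta_D+\II(N;W'\mid V).
\]
\end{observation}
\begin{proof}
The first two statements follow from (F3). Let $V^*$ be the cyclic successor of $V$ in the window. It differs from the successor of $V$ in the original path with probability at most $1/s$, and $(V^*,W')$ has the law of $(V,W')$. Hence
\[
\II(V;V^*\mid W')=\lambda-2\,\II(V;W')+\II(V,V^*;W')+o(1),
\]
and the last information term is at most $\II(\omega;W')$. The bound on $\Delta'_D$ follows from (F2) applied to $\pp(N\mid V,W')/\pp(N\mid V)$. Discarding multiplies $\pp(N\mid V,W')$ by at most $1/\Pr[\text{kept}\mid V,W']$, whose logarithm has expectation $o(1)$ on the kept outcomes.
\end{proof}

\subsection{Random walks and a subroutine}

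Fix a constant $\eps>0$, and let $n^{\Omega(1)}\le r\le t\,n^{-\Omega(1)}$. The \emph{$r$-walk} is the stationary Markov chain on vertices in which two consecutive positions have the law of $(X_\iota,X_{\iota+h})$, with $h$ uniform in $\{0,\dots,r-1\}$. Let $c_k$ be the mutual information between two positions that are $k$ steps apart. As $1\ge c_1\ge c_2\ge\cdots\ge0$, there is a least $k\ge1$ with $c_k-c_{k+1}\le\eps$, and $k=O(1)$. Put $c(r)=c_k$.

Given a random vertex $Z$ with the law of $X$, let $Z^+$ be the result of $k$ steps of the walk from $Z$, and let $Z^-$ be the result of $k$ steps of the reversed walk. Both use new randomness. Then $Z^\pm$ have the law of $X$, $\II(Z;Z^\pm)=c(r)$, and $Z^-\to Z\to Z^+$ with probability $1-o(1)$. By \eqref{eq:exit}, every fixed down-set $F$ satisfies
\begin{equation}\label{eq:walkexit}
\Pr[Z^-\in F,\ Z^+\notin F]\le 2kr/t .
\end{equation}

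\paragraph{Subroutine $\Loc(r)$.} Take the window of length $r$ and refine by $W'=(V_1^-,V_r^+)$.

\begin{lemma}\label{lem:localize}
Up to additive terms $o(1)$, the output of $\Loc(r)$ has the following properties.
\begin{enumerate}[(a)]
\item $\Delta'_D\le\Delta_D+2\eps$, $\lambda'\le\lambda-c(r)+3\eps$, and $\HH(X)$ drops by at least $c(r)-\eps$.
\item $\mu'\le \HH(V_1^-\mid A)-\HH(X\mid A)+2\eps$.
\item If the system is unranked, then $\mu'-\log r\le\mu-\log t+\chi\log(t/r)+2\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each of the pairs $(V_1,V)$ and $(V,V_r)$ is distributed as one step of the $r$-walk. So each coordinate of $W'$ has mutual information $c_k$ with $\omega$ and $c_{k+1}$ with $V$. The two coordinates are independent given $\omega$. Therefore
\[
\II(\omega;W')-\II(V;W')=\II(\omega;W'\mid V)=\HH(W'\mid V)-\HH(W'\mid\omega)\le2(c_k-c_{k+1})\le2\eps,
\]
and $\II(V;W')\ge c(r)-\eps$. Observation~\ref{obs:refine} now gives (a).

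By \eqref{eq:chain}, $\II(A;V\mid W')\le\mu-\II(A;W')+2\eps$. Part (b) follows because $\mu=\HH(X)-\HH(X\mid A)$ and $\II(A;W')\ge\HH(X)-\HH(V_1^-\mid A)$.

For (c), consider the event that $V_1^-\in A$ and $V_r^+\notin A$. It has probability at least $1-\chi-o(1)$, by (S2) applied to the first step from $V_r$. If $A$ were independent of $W'$, it would have probability at most $(2k+1)r/t$ by \eqref{eq:exit}. So $\II(A;W')\ge(1-\chi)\log(t/r)-o(1)$ by (F1).
\end{proof}

\subsection{An approximate order}

Let $Y$ be a random vertex with the law of $X$. For vertices $x,y$ and a parameter $\eta\le n^{-\Omega(1)}$, define
\[
q(x,y)=\Pr[y\to Y,\ x\not\to Y]+\Pr[Y\to x,\ Y\not\to y],\qquad \rho(x,y)=\min\{1,q(x,y)/\eta\},
\]
separately for each context. Both functions obey the directed triangle inequality, and both vanish when $x\to y$. For jointly distributed random vertices we write $\rho[U,U']=\EE\,\rho(U,U')$. We have
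\begin{equation}\label{eq:rho}
\rho[X_\iota,X_{\iota+h}]\le h/t,\qquad \rho[X_{\iota+h},X_\iota]\le 2h/(\eta t).
\end{equation}
The first bound is the probability of wrapping around. The second is \eqref{eq:exit} for the down-sets $\{x:x\to Y\}$ and $\{x:Y\not\to x\}$.

The next lemma says that a well-mixed walk turns the approximate order into the exact one.

\begin{lemma}\label{lem:absorb}
Suppose that $c(r)\le\frac1{100}\log(1/\eta)$. Let $Z$ have the law of $X$, let $U$ be any random vertex jointly distributed with $Z$, and generate $Z^\pm$ by the $r$-walk. Then
\[
\Pr[Z^-\not\to U]\le\rho[Z,U]+0.01+o(1),\qquad \Pr[U\not\to Z^+]\le\rho[U,Z]+0.01+o(1).
\]
\end{lemma}
\begin{proof}
Consider the event that $q(Z,U)\le\eta$, $Z^-\to Z$ and $Z^-\not\to U$. If $Z^-$ were independent of $(Z,U)$, this event would have probability at most $\eta$, by the definition of $q$. Since $\II(Z^-;Z,U)=c(r)$, its true probability is at most $0.01+o(1)$ by (F1). Moreover, $\Pr[q(Z,U)>\eta]\le\rho[Z,U]$ and $\Pr[Z^-\not\to Z]=o(1)$. This proves the first bound, and the second is symmetric.
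\end{proof}

\section{A Growth Inequality}\label{sec:growth}

Our first inequality says that if very many names pass through each vertex, then $\lambda$ exceeds any fixed multiple of $\log t$.

\begin{lemma}\label{lem:growth}
For every $a\ge1$ there is $b=b(a)\ge1$ with the following property. For every constant $\theta>0$ and all large $n$, no unranked path system of length $t\ge n^\theta$ satisfies both $\lambda\le a\log t$ and $\Delta_D\le\log t$, where $D=b\log t$.
\end{lemma}

Let $\alpha=1/(1000a)$. The proof iterates the following claim.

\begin{claim}\label{clm:round}
Suppose that an unranked system has $\chi\le0.01$ and $\lambda\le a'\log t$, where $a'\le a$. Then it has a refinement of length $t'\ge\sqrt t$ with $\lambda'\le(a'-\alpha/4)\log t'$ and $\Delta'_D\le\Delta_D+3a\log t$.
\end{claim}
\begin{proof}
Since $t\ge n^{\Omega(1)}$, we can fix a constant $0<\eps\le\frac{\alpha}{100}\log t$. Let $r=\lfloor t^{1-\alpha}\rfloor$. We consider two cases.

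\paragraph{Case 1. $c(r)\ge\frac1{400}\log t$.} Apply $\Loc(r)$. By Lemma~\ref{lem:localize}(a),
\[
\lambda'\le(a'-\tfrac1{400})\log t+3\eps+o(1).
\]
This suffices, because $(a'-\alpha/4)(1-\alpha)\ge a'-\alpha/4-a\alpha\ge a'-\frac1{800}$. The same lemma bounds $\Delta'_D$.

\paragraph{Case 2. $c(r)<\frac1{400}\log t$.} Set $\eta=t^{-1/2}$, so that Lemma~\ref{lem:absorb} applies. Let
\[
s_j=3^j\lfloor t^{1-\alpha/(4a)}\rfloor,\qquad \gamma_j=3^j\big(3s_0/t+2t^{-1/2}\big).
\]
A \emph{$j$-hub} is a random vertex $Z$, jointly distributed with $\omega$, that has the law of $X$ and satisfies
\[
\rho[X_{\iota-s_j},Z]+\rho[Z,X_{\iota+s_j}]\le\gamma_j .
\]
Let $m_j$ be the minimum of $\II(\omega;Z)$ over all $j$-hubs. By \eqref{eq:rho}, a fresh successor of $X$ is a $j$-hub. So the minimum exists by compactness, and $0\le m_j\le\lambda\le1$. Hence there is $j=O(1)$ with $m_j-m_{j+1}\le\eps$. Put $s=s_j$, and note that $\gamma_j=o(1)$.

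Shifting $\iota$ preserves the law of the state. Generate an optimal $j$-hub $Z_1$ from the state shifted by $-2s$, and an optimal $j$-hub $Z_2$ from the state shifted by $2s$, independently given $\omega$. We refine by $W'=(Z_1,Z_2)$, with the window of length $s$. By \eqref{eq:two},
\begin{equation}\label{eq:g1}
\II(\omega;W')=2m_j-\II(Z_1;Z_2).
\end{equation}
This is at most $2\lambda$, which gives the bound on $\Delta'_D$.

Let $Y$ be a copy of $V$ given $W'$. Then $\rho[Z_1,Y]=\rho[Z_1,V]$ and $\rho[Y,Z_2]=\rho[V,Z_2]$. By the triangle inequality and \eqref{eq:rho},
\begin{align*}
\rho[X_{\iota-3s},Y]+\rho[Y,X_{\iota+3s}]&\le\rho[X_{\iota-3s},Z_1]+\rho[Z_1,V]+\rho[V,Z_2]+\rho[Z_2,X_{\iota+3s}]\\
&\le2\gamma_j+3s/t\le\gamma_{j+1}.
\end{align*}
So $Y$ is a $(j+1)$-hub, and
\begin{equation}\label{eq:g2}
\II(V;W')=\II(Y;W')\ge\II(Y;\omega)\ge m_{j+1}.
\end{equation}

It remains to bound $\II(Z_1;Z_2)$ from below. Generate $Z_1^\pm$ and $Z_2^\pm$ by the $r$-walk, and let $U$ be a fresh successor of $X_{\iota-3s}$. By \eqref{eq:rho}, each of $\rho[Z_1,X]$, $\rho[X,Z_2]$, $\rho[U,Z_1]$ and $\rho[Z_2,X_{\iota+3s}]$ is $o(1)$. Four applications of Lemma~\ref{lem:absorb} and the bound on $\chi$ show that, with probability at least $0.9$,
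\[
Z_1^-\to X\to Z_2^+,\qquad U\to Z_1^+,\qquad Z_2^-\to X_{\iota+3s},\qquad U\notin A .
\]
In that case $Z_2^-\in A$ and $Z_1^+\notin A$. So the event
\[
\mathcal E=\{Z_1^-\to Z_2^+\text{ and }Z_1^+\not\to Z_2^-\}
\]
has probability at least $0.9$.

Suppose instead that the pairs $(Z_1^-,Z_1^+)$ and $(Z_2^-,Z_2^+)$ were independent. If $\mathcal E$ holds and $Z_1^+\not\to Z_2^+$, then the first pair leaves the down-set $\{x:x\to Z_2^+\}$. If $\mathcal E$ holds and $Z_1^+\to Z_2^+$, then the second pair leaves the down-set $\{x:Z_1^+\not\to x\}$. By \eqref{eq:walkexit}, $\mathcal E$ would have probability at most $4kr/t$. Thus (F1) and data processing give $\II(Z_1;Z_2)\ge0.9\,\alpha\log t-o(1)$.

Combining this with \eqref{eq:g1}, \eqref{eq:g2} and Observation~\ref{obs:refine}, we get
\[
\lambda'\le(a'-0.9\,\alpha)\log t+2\eps+o(1).
\]
This suffices, because $(a'-\alpha/4)\log s\ge(a'-\alpha/2)\log t-o(1)$.
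\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Let $R=\lceil4a/\alpha\rceil+1$ and $b=1600aR$. Suppose that such a system exists, and apply Claim~\ref{clm:round} $R$ times. The length stays at least $n^{\theta2^{-R}}$. The value $\Delta_D$ stays at most $4aR\log t$, where $t$ is the original length, so \eqref{eq:chi} gives $\chi\le0.01$ throughout. At the end $\lambda<0$, which is impossible.
\end{proof}

\section{A Cut Inequality}\label{sec:cut}

Our second inequality improves Lemma~\ref{lem:basic} by a term that is linear in $D$. It is important that the constant $c_0$ does not depend on $D$.

\begin{lemma}\label{lem:cut}
For every $\theta\in(0,1)$ there is $c_0>0$ with the following property. For every constant $D\in(0,\theta]$ there is $\eps_0>0$ such that, for all large $n$, every unranked path system of length $t\ge n^\theta$ with $\Delta_D\le\eps_0$ satisfies $\mu\ge\log t+c_0D$.
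\end{lemma}

We use the constants
\[
\Lambda=\frac2\theta,\qquad R=\lceil4000\Lambda^2\rceil,\qquad p=\frac{5^{-R-1}}{100},\qquad g_1=\frac{pD}{4\Lambda},\qquad g_2=\frac{g_1}{200\Lambda},
\]
and set $c_0=g_2/(4D)$, which depends only on $\theta$. The constants $\eps,\eps_0>0$ are taken sufficiently small in terms of $\theta$ and $D$.

\subsection{Step 1. Finding a scale at which the walks mix}

Let $r_i=\lfloor tn^{-g_i}\rfloor$, where $t$ is the current length. While $c(r_i)>\Lambda g_i$ for some $i\in\{1,2\}$, apply $\Loc(r_i)$.

Such a call lowers $\log t$ by $g_i+o(1)$, and it lowers $\HH(X)\le1$ by at least $0.9\Lambda g_i$. So there are at most $1/g_2$ calls, the values $g_i$ used sum to at most $\theta/1.8$, and all lengths stay above $n^{\theta/3}$. By Lemma~\ref{lem:localize}(a), we have $\Delta_D\le\eps_0+3\eps/g_2$ throughout. By \eqref{eq:chi}, we can therefore keep $\chi$ below any prescribed positive constant. By Lemma~\ref{lem:localize}(c), we may then assume that $\mu-\log t$ grows by at most $g_2/10$ in total.

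From now on we work with the final system, in which $c(r_1)\le\Lambda g_1$, $c(r_2)\le\Lambda g_2$ and $\chi\le0.01$. It suffices to prove that $\mu-\log t\ge g_2/2$ in this system.

\subsection{Step 2. Conditioning on two labels}

Set $\eta=n^{-g_1/2}$. Then $c(r_2)\le\frac1{100}\log(1/\eta)$, so Lemma~\ref{lem:absorb} applies to the $r_2$-walk.

\paragraph{Labels.} Let $Z$ have the law of $X$, and generate $Z^+$ by the $r_1$-walk. The \emph{label} $L$ of $Z$ is $Z^+$ if $\pp(Z^+\mid Z)\le n^{D/4}\pp(Z^+)$, and is a special symbol $\bot$ otherwise. We let $\rho=1$ whenever one of its arguments is $\bot$. By (F2) and Markov's inequality, $\Pr[L=\bot]\le p+o(1)$. Together with \eqref{eq:rho}, this gives
\begin{equation}\label{eq:label}
\rho[Z,L]+\rho[L,Z]\le3p,\qquad \II(Z;L)\le c(r_1)+\log2\le\Lambda g_1+o(1).
\end{equation}

\paragraph{Moves.} Let $\gamma_j=5^{j+1}p$. A \emph{$j$-move} is a random triple $(A,U,U')$ such that both $(A,U)$ and $(A,U')$ have the law of $(A,X)$, and $\rho[U,U']\le\gamma_j$. Let $m_j$ be the minimum of $\II(U;U'\mid A)$ over all $j$-moves.

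Let $L$ be the label of $X$, and let $X'$ be a copy of $X$ given $(A,L)$. By \eqref{eq:label}, $(A,X,X')$ is a $0$-move, and
\[
m_0\le\II(X;L\mid A)\le\II(X;L)\le Rg_2/20+o(1).
\]
The middle inequality holds because $L$ is generated from $X$ alone. Hence there is $j<R$ with $m_j-m_{j+1}\le g_2/10$. Fix an optimal $j$-move $(A,U,U')$.

\paragraph{The refinement.} Take the window of length $s=\lfloor tn^{-\eps}\rfloor$. Sample $Z_1$ from the law of $U$ given $A$ and $U'=V_1$. Sample $Z_2$ from the law of $U'$ given $A$ and $U=V_s$. The two samples are independent given $\omega$. Let $L_1,L_2$ be their labels, and refine by $W'=(L_1,L_2)$.

\begin{claim}\label{clm:down}
$\mu'\le\mu-0.7g_2+o(1)$.
\end{claim}
\begin{proof}
Since $\rho[Z_1,Z_2]\le2\gamma_j+o(1)$, the triple $(A,Z_1,Z_2)$ is a $(j+1)$-move. By data processing and \eqref{eq:two},
\begin{equation}\label{eq:c1}
\II(V;W'\mid A)\le\II(\omega;Z_1,Z_2\mid A)=2m_j-\II(Z_1;Z_2\mid A)\le2m_j-m_{j+1}.
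\end{equation}
Let $Y$ be a copy of $V$ given $W'$. As $\rho[L_1,Y]=\rho[L_1,V]$, we have
\[
\rho[Z_1,Y]\le\rho[Z_1,L_1]+\rho[L_1,Z_1]+\rho[Z_1,V]\le3p+\gamma_j+o(1)\le2\gamma_j .
\]
In the same way, $\rho[Y,Z_2]\le2\gamma_j$. Let $Z_2'$ be a copy of $Z_2$ given $(A,Y)$. Then $\rho[Z_1,Z_2']\le4\gamma_j$, so $(A,Z_1,Z_2')$ is a $(j+1)$-move. It follows that $\II(Z_1;Y\mid A)\ge\II(Z_1;Z_2'\mid A)\ge m_{j+1}$, and
\begin{equation}\label{eq:c2}
\II(V;W')=\II(Y;W')\ge\II(Y;A,Z_1)\ge\II(Y;A)+m_{j+1}.
\end{equation}

Next we bound $\II(Y;A)$. Generate $Y^\pm$ by the $r_2$-walk, and let $\tilde Z$ be a fresh successor of $Z_1$. Both $(A,Z_1)$ and $(A,Z_2)$ have the law of $(A,X)$. So $Z_2\in A$ always, and $\tilde Z\notin A$ with probability at least $0.99-o(1)$. Also $\rho[\tilde Z,Y]\le2\gamma_j+o(1)$ by \eqref{eq:rho}, and $2\gamma_j\le0.01$. By Lemma~\ref{lem:absorb}, with probability at least $0.9$ we have $Y^-\to Z_2$, $\tilde Z\to Y^+$ and $\tilde Z\notin A$. These imply $Y^-\in A$ and $Y^+\notin A$. By \eqref{eq:walkexit} and (F1),
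\[
\II(Y;A)\ge\II(Y^-,Y^+;A)\ge0.9g_2-o(1).
\]
Finally, \eqref{eq:chain}, \eqref{eq:c1} and \eqref{eq:c2} give
\[
\II(A;V\mid W')=\mu+\II(V;W'\mid A)-\II(V;W')\le\mu+2(m_j-m_{j+1})-0.9g_2+o(1).\qedhere
\]
\end{proof}

\begin{claim}\label{clm:up}
$\mu'\ge\log t-g_2/10$.
\end{claim}
\begin{proof}
Let $Q_0$ be the law of $X$ with an extra unit of mass on $\bot$, and let $Q=Q_0\times Q_0$. By the definition of labels, $\pp(W'\mid\omega)\le n^{D/2}Q(W')$. By Bayes' rule,
\[
\pp(N\mid V,W')\le\pp(N\mid V)\cdot n^{D/2}\cdot\frac{Q(W')}{\pp(W'\mid V)} .
\]
So $\Delta'_{D/2}\le\Delta_D+o(1)$ by (F2). By \eqref{eq:chi}, $\chi'$ is as small as we wish. Lemma~\ref{lem:basic} gives $\mu'\ge\log t-\eps-3\sqrt{\chi'}-o(1)$, which proves the claim.
\end{proof}

Claims~\ref{clm:down} and~\ref{clm:up} give $\mu-\log t\ge0.6g_2-o(1)\ge g_2/2$. This completes the proof of Lemma~\ref{lem:cut}.

\section{Subset Distance Preservers}\label{sec:preserver}

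We now prove Theorem~\ref{thm:preserver}. Let $c_0$ be the constant of Lemma~\ref{lem:cut} for $\theta=1/10$, and set
\[
K=7+\lceil12/c_0\rceil,\qquad b=b(3K),\qquad y=\frac1{500Kb},\qquad \delta=\frac y{100},\qquad d=n^{2/5-2\delta},
\]
where $b(\cdot)$ is from Lemma~\ref{lem:growth}. The constant $\eps>0$ is chosen last and is sufficiently small. Assume for contradiction that $|S|\le n^{3/5+\delta}$ and that some minimal subset preserver for $S$ has more than $n^{7/5-\delta}$ edges.

\subsection{Private edges}

A \emph{demand} is a pair of distinct connected vertices of $S$. Given a preserver $H$ for a set of demands, an edge is \emph{essential} to a demand if it lies on all shortest paths of that demand in $H$. It is \emph{private} to the demand if it is essential to this demand and to no other demand of the set.

\begin{lemma}\label{lem:private}
There are a set of demands, a preserver $H$ for it, and integers $P\le|S|^2$ and $\ell$ with $P\ell\ge nd$, such that $P$ of the demands each have $3\ell$ private edges whose endpoints have degree at least $d$ in $H$.
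\end{lemma}
\begin{proof}
Start with all demands and the given minimal preserver. Let $m$ be the current number of demands. While some demand has fewer than $q=|E(H)|/(6m\ln n)$ private edges, remove it, and delete edges until $H$ is a minimal preserver for the remaining demands.

In a minimal preserver every edge is essential to some demand, and an edge essential to a remaining demand is never deleted. So a step deletes only private edges of the removed demand, which form at most a $1/(6m\ln n)$ fraction of $E(H)$. These fractions sum to at most $1/2$. Hence the process ends with $mq\ge n^{7/5-\delta}/(12\ln n)$, and with at least $q$ private edges for each demand.

At most $nd=o(mq)$ edges have an endpoint of degree below $d$. So at least half of the demands have $q/2$ private edges without such an endpoint. Take $\ell=\lfloor q/6\rfloor$.
\end{proof}

From now on, all distances and balls are taken in $H$. For each of the $P$ demands, fix an oriented shortest path and call its last vertex its \emph{sink}. Split its $3\ell$ chosen private edges, in path order, into \emph{parts} $1$, $2$ and $3$ of $\ell$ edges each. Our parameters satisfy
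\begin{equation}\label{eq:params}
\log\ell\ge\frac15-4\delta,\qquad \log\frac{n|S|}{P\ell}\le\frac15+3\delta,\qquad \log\frac{P\ell\cdot\ell d}{n^2}\ge-8\delta .
\end{equation}

For a sink $T$, define the \emph{excess} and the associated sets
\[
\ex_T(z,x)=\dist(z,x)+\dist(x,T)-\dist(z,T),\qquad C_T(x,\sigma)=\{z:\ex_T(z,x)\le\sigma\}.
\]
We let the excess be infinite outside the component of $T$. Inside it, the excess is a nonnegative integer, it obeys the directed triangle inequality, and $\ex_T(z,x)\le2\,\dist(z,x)$. As $x$ moves along a shortest path toward $T$, the value $\ex_T(z,x)$ does not increase. In particular, if $v$ precedes $x$ on such a path, then
\begin{equation}\label{eq:ball}
\ball(v,r)\subseteq C_T(x,2r).
\end{equation}

\begin{lemma}\label{lem:meet}
Let $\pi\ne\pi'$ be two of the paths, both through a vertex $x$, and let $T$ be the sink of $\pi$. Number their edges starting from $x$. Suppose that edge number $u+1$ of $\pi$ is private to $\pi$, that edge number $u'+1$ of $\pi'$ is private to $\pi'$, and that $u\ge u'$.
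\begin{enumerate}[(a)]
\item The sink of $\pi'$ is not $T$.
\item Let $x'$ lie on $\pi'$ at least $u'+1$ edges after $x$. Suppose that $u=u'$, or that $\pi'[x,x']$ contains a private edge of $\pi'$ with number greater than $u+1$. Then $\ex_T(x,x')>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the two edges $e$ and $e'$. They are distinct. Any shortest $x$--$T$ path can replace the end of $\pi$, so it contains $e$, necessarily as edge number $u+1$.

For (a), suppose that $\pi'$ ends at $T$. Then $u'<u$. Every shortest path of the demand of $\pi'$ uses $e'$. Its part after $e'$ extends the part of $\pi'$ from $x$ through $e'$ to a shortest $x$--$T$ path, and so contains $e$. Thus $e$ is essential to two demands, a contradiction.

For (b), suppose that $\ex_T(x,x')=0$. Then $\pi'[x,x']$ extends to a shortest $x$--$T$ path. If $u=u'$, this gives $e=e'$, which is false. Otherwise $e$ lies on $\pi'[x,x']$ strictly between $e'$ and another private edge $e''$ of $\pi'$. The demand of $\pi'$ has a shortest path that avoids $e$, and that path uses both $e'$ and $e''$. Splicing in its part between $e'$ and $e''$ gives a shortest $x$--$T$ path that avoids $e$, a contradiction.
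\end{proof}

\subsection{From shortest paths to path systems}

A \emph{marking} with parameters $(t_0,h)$ selects a subfamily of the paths, and $t_0$ private edges on each selected path, called its \emph{anchors}. Each anchor has $h$ \emph{marks}: for each \emph{offset} $0\le u<h$, the vertex of the path that lies $u$ edges before the tail of the anchor. If $h>1$, we require that all marks exist, and that between any two consecutive anchors there is a private edge of the path separated from each of them by at least $h$ edges. Let $M$ be the number of pairs consisting of a selected path and one of its marks.

\begin{observation}\label{obs:system}
Consider any distribution over a selected path $\pi$ with sink $T$, an offset $u$, a vertex $z$, and $t$ consecutive marks of $\pi$ with offset $u$, on which $\ex_T(z,\cdot)$ has a constant finite value $\nu$. Define $x\to x'$ by $\dist(z,x')=\dist(z,x)+\dist(x,x')$, with vertices outside the component of $z$ related only to themselves. Then these marks satisfy (S1) and (S2) with context $z$, name $\pi$, rank $u$, and the cut $A=(T,\nu)$ standing for $\{x:\ex_T(z,x)\le\nu\}$.
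\end{observation}
\begin{proof}
The relation $x\to x'$ is equivalent to $\ex_T(z,x')=\ex_T(z,x)+\ex_T(x,x')$. So $A$ is a down-set and (S1) holds. In the setting of (S2) we have $X_i\to X'_{j+1}$, and Lemma~\ref{lem:meet}(b) gives $\ex_T(X_i,X'_{j+1})>0$. Hence $\ex_T(z,X'_{j+1})>\nu$.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $\sigma\ge1$, and take a marking with $t_0\ge\sigma n^{1/6}$. Suppose that $|C_T(v,\sigma)|\ge\beta$ for every selected path, where $T$ is its sink and $v$ is its earliest mark. Then there is a path system, unranked if $h=1$, with
\[
\log t\ge\log\frac{t_0}\sigma-3\eps,\qquad \mu\le\log\frac{n|S|\sigma}M+4\eps,\qquad \Delta_D\le3\eps\ \text{ for all }D\le\log\frac{M\beta}{n^2}.
\]
\end{lemma}
\begin{proof}
Let $R=\lceil1/\eps\rceil$. On each selected path $\pi$, form $R$ consecutive groups of $\lfloor t_0/R\rfloor$ anchors, numbered from $0$. Let $v_j$ be the earliest mark of group $j$, let $v_R=T$, and let $C_j=C_T(v_j,2^j\sigma)$. Then $C_0\subseteq\cdots\subseteq C_R$. So there is $j=j(\pi)<R$ with $|C_{j+1}|\le n^\eps|C_j|$.

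Choose $\pi$ and an offset uniformly at random, and choose $z$ uniformly from $C_j$. Cut group $j$ into runs of $t_1=\lfloor t_0n^{-\eps}/\sigma\rfloor$ consecutive anchors, ignoring a remainder, and choose a run uniformly. Along group $j$, the value $\ex_T(z,\cdot)$ is a nonincreasing integer in $[0,2^R\sigma]$. So it is constant on the marks of the chosen run with probability $1-o(1)$, and we condition on this event. Observation~\ref{obs:system} gives a path system of length $t_1$.

In the rest of the proof we display the conditioning on $z$ explicitly. By construction,
\begin{equation}\label{eq:mass}
\pp(N,X,z)\le\frac{O(1)}{M|C_j|}\le\frac{O(1)}{M\beta}.
\end{equation}
There are at most $n^2$ pairs $(X,z)$. So (F2), with $Q$ uniform on these pairs, gives $\Delta_D=o(1)$ for $D\le\log(M\beta/n^2)$.

We now apply $\Loc(\lfloor t_1n^{-\eps}\rfloor)$. The bounds on the length and on $\Delta_D$ follow at once. Write $Y=V_1^-$. Since $\nu$ takes $O(\sigma)$ values, Lemma~\ref{lem:localize}(b) bounds the new value of $\mu$ by
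\begin{equation}\label{eq:mu}
\HH(Y\mid A,z)-\HH(X\mid A,z)+2\eps+o(1)\le\HH(Y,z\mid T)-\HH(X,z\mid T)+\log\sigma+2\eps+o(1).
\end{equation}
By Lemma~\ref{lem:meet}(a), the pair $(X,T)$ determines $N$. So \eqref{eq:mass} gives
\[
\HH(X,z\mid T)\ge\HH(N,X,z)-\log|S|\ge\log M+\EE\log|C_j|-\log|S|-o(1).
\]
With probability $1-o(1)$ we have $Y\to V_1$, and then
\[
\ex_T(z,Y)+\ex_T(Y,V_1)=\ex_T(z,V_1)\le2^j\sigma .
\]
In that case $z\in C_T(Y,2^j\sigma)\subseteq C_T(V_1,2^{j+1}\sigma)\subseteq C_{j+1}$. The first of these sets is determined by $(Y,T,j)$, and $j$ takes $O(1)$ values. Hence
\[
\HH(Y,z\mid T)\le\log n+\EE\log|C_{j+1}|+o(1)\le\log n+\EE\log|C_j|+\eps+o(1).
\]
Substituting both estimates into \eqref{eq:mu} proves the bound on $\mu$.
\end{proof}

Let $J=\lceil n^y\rceil$. A \emph{gap} of a path is the subpath strictly between two consecutive edges of part~$2$. A gap is \emph{long} if it has at least $J^4$ edges. The next three subsections reach a contradiction in three cases that cover all possibilities.

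\subsection{Handling long gaps}

Suppose that at least $P/2$ paths have at least $\ell/J$ long gaps. On each of them, take as anchors the edges that end every second long gap, keeping $t_0=\lfloor\ell/(2J)\rfloor$ anchors, and let $h=J^4$. The edges that end the skipped long gaps show that this is a marking. It has $M=\Omega(P\ell J^3)$.

The tails of the edges of part $1$ have degree at least $d$, and any vertex has at most three neighbors on a shortest path. By \eqref{eq:ball}, Lemma~\ref{lem:slice} applies with $\sigma=2$ and $\beta=\ell d/3$. By \eqref{eq:params}, the resulting system satisfies
\[
\log t\ge\tfrac15-y-4\delta-3\eps-o(1),\qquad \mu\le\tfrac15-3y+3\delta+4\eps+o(1),\qquad \Delta_{2y}\le3\eps .
\]
So $\mu\le\log t-y$, while $\chi\le3\eps/y+o(1)$ by \eqref{eq:chi}. For small $\eps$ this contradicts Lemma~\ref{lem:basic}.

\subsection{Handling small balls}

We may now assume that at least $P/2$ paths have fewer than $\ell/J$ long gaps. Cut part $2$ of each such path into \emph{blocks} of $\lfloor J/4\rfloor$ consecutive private edges, and drop the blocks that contain a long gap. At least $2\ell/J$ blocks remain on each path, and each spans a subpath of length at most $J^5/2$. The \emph{center} of a block is the tail of its first edge. A block with center $v$ is \emph{small} if $|\ball(v,J^5)|\le dJ^K$, and \emph{large} otherwise.

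Suppose that at least $P/4$ paths have at least $\ell/J$ small blocks. Use the marking with $h=1$ whose anchors are the edges of part $2$. Choose a small block uniformly among all small blocks, and a uniformly random neighbor $z$ of its center. Along the block, $\ex_T(z,\cdot)$ is nonincreasing and lies in $\{0,1,2\}$. So among three disjoint runs of $t=\lfloor J/12\rfloor$ consecutive marks in the block, there is one on which it is constant. Choose such a run. Observation~\ref{obs:system} gives an unranked path system with $\log t=y+o(1)$ and
\[
\pp(N,X,z)\le\frac{O(1)}{P\ell\cdot d}\le\frac{O(1)}{nd^2}.
\]

Given $z$, the vertex $X$ lies in $\ball(z,J^5/2+1)$. This set is contained in the ball of a small block, so it has at most $dJ^K$ vertices. Hence at most $ndJ^K$ pairs $(X,z)$ occur, and (F2) gives $\Delta_D=o(1)$ for all $D\le\log(d/J^K)$. By the choice of $y$, this range includes $D=b\log t$.

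By (S1) and (S2), the triple $(z,X_\iota,X_{\iota+1})$ determines $N$ on the event $\iota\ne t$. Therefore
\[
\HH(X_\iota,X_{\iota+1}\mid z)\ge\HH(N,X,z)-\log n-o(1)\ge2\log d-o(1).
\]
It follows that
\[
\lambda\le2\log(dJ^K)-2\log d+o(1)\le3K\log t .
\]
This contradicts Lemma~\ref{lem:growth}.

\subsection{Handling large balls}

In the remaining case, at least $P/4$ paths have at least $\ell/J$ large blocks. On each of them, keep one out of every $2J^5+1$ consecutive large blocks. The kept centers are more than $2J^5$ apart, so their balls of radius $J^5$ are disjoint. These balls together contain at least
\[
\beta=\frac{\ell}{3J^6}\cdot dJ^K
\]
vertices. Take the edges of part $3$ as anchors, with $t_0=\ell$ and $h=1$, so that $M\ge P\ell/4$. By \eqref{eq:ball}, Lemma~\ref{lem:slice} applies with $\sigma=2J^5$. By \eqref{eq:params}, we obtain an unranked system with
\[
\log t\ge\tfrac15-5y-4\delta-3\eps-o(1),\qquad \mu\le\tfrac15+5y+3\delta+4\eps+o(1),\qquad \Delta_{(K-7)y}\le3\eps .
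\]
In particular, $t\ge n^{1/10}$ and $\mu\le\log t+11y$.

Now apply Lemma~\ref{lem:cut} with $D=(K-7)y\le1/10$, having chosen $\eps\le\eps_0/3$. It gives
\[
\mu\ge\log t+c_0(K-7)y\ge\log t+12y .
\]
This last contradiction completes the proof of Theorem~\ref{thm:preserver}.

\section{Four-Additive Spanners}\label{sec:spanner}

We deduce Theorem~\ref{thm:spanner}, with $\delta_0=\delta/2$, by the standard clustering argument.

\subsection{Algorithm description}

Call a vertex \emph{heavy} if its degree is at least $d_0=n^{2/5-\delta/2}$, and \emph{light} otherwise. The greedy hitting set algorithm finds a set $S$ of $O(n\ln n/d_0)$ vertices that contains a neighbor of every heavy vertex. The spanner $H$ consists of
\begin{enumerate}[(i)]
\item all edges incident to light vertices;
\item one edge from each heavy vertex to a neighbor in $S$; and
\item a minimal subset preserver for $S$, found by starting from $G$ and deleting edges for as long as all distances within $S$ are preserved.
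\end{enumerate}

\subsection{Stretch analysis}

Consider a shortest path from $u$ to $v$ in $G$. If it has no heavy vertex, it lies in $H$. Otherwise, let $u'$ and $v'$ be its first and last heavy vertices, and let $s,s'\in S$ be their neighbors from (ii). The parts of the path before $u'$ and after $v'$ lie in $H$, and
\[
\dist_H(u',v')\le\dist_G(s,s')+2\le\dist_G(u',v')+4 .
\]
Hence $\dist_H(u,v)\le\dist_G(u,v)+4$.

\subsection{Size and runtime analysis}

Parts (i) and (ii) contain $O(nd_0)=O(n^{7/5-\delta/2})$ edges. For large $n$ we have $|S|\le n^{3/5+\delta}$, so part (iii) contains at most $n^{7/5-\delta}$ edges by Theorem~\ref{thm:preserver}. One pass over the edges finds a minimal preserver, and each test takes $|S|$ breadth-first searches. The algorithm is therefore deterministic and runs in polynomial time. This proves Theorem~\ref{thm:spanner}.

\end{document}
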